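# The covering density of a random lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a Haar–Siegel random lattice in $\mathbb R^n$ has sphere covering density $\frac12 n\log n+O(n\log\log n)$ with high probability. For an arbitrary convex body $K$, its covering density is with high probability at most $n\log\partial(K)+O(n\log\log n)$, where $\partial(K)\le Cn$ is the least isoperimetric ratio of an affine image of $K$. This determines the typical covering exponents introduced by Ordentlich, Regev and Weiss. It also shows that Rogers' bound $(1+o(1))n\log n$ for unrestricted coverings is attained by lattices.

## 1. Introduction

For a convex body $K\subset\mathbb R^n$ and a lattice $L$, the *covering density* $\Theta_K(L)$ is the least value of $|\rho K|/\operatorname{covol}(L)$ such that $L+\rho K=\mathbb R^n$. Here $|\cdot|$ is volume. We write $B$ for the Euclidean unit ball.

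**Previous existence results.** Rogers [R2] proved that every $K$ has a covering by translates of density $(1+o(1))n\log n$. For balls the best bound is $(\frac12+o(1))n\log n$; see Dumer [Du] and Bukh, Gao, Liu, Pikhurko and Sun [BG+]. These are not lattice coverings.

For lattices, Rogers' bound $n^{\log_2\log n+O(1)}$ [R3] was improved to $O(n^2)$ by Ordentlich, Regev and Weiss [ORW]. In 2026, Li and Liu [LL] obtained $n\log n(\log\log n)^{O(1)}$, and a preprint of OpenAI [OAI] obtained $Cn\log n$ with an unspecified absolute constant. Some bodies require density $cn\log n$ [LL]. For balls the best lower bound has order $n$ [CFR].

**Previous results for random lattices.** The bounds in [LL, OAI] use specially constructed lattices. For a Haar–Siegel random lattice, the best upper bound has remained the quadratic bound of [ORW], even for balls. Lund [Lu] extended that bound to smooth coverings, and showed that better hashing estimates for arbitrary sets cannot take the finite-field method below $n^2$.

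Following [ORW], let $\tau$ be the infimum of those $s$ for which $\inf_K\mathbb P(\Theta_K(L)<n^s)\to1$. Let $\tau_\circ$ be the same quantity for the ball. It was known that $1\le\tau_\circ\le\tau\le2$, and [ORW] asked whether the upper bound can be improved.

**New results.** Let $S$ denote surface area, and put
$$\partial(K)=\min_{g\in GL_n(\mathbb R)}\frac{S(gK)}{|gK|^{1-1/n}}.$$
We have $\partial(B)\sim\sqrt{2\pi en}$, and $\partial(B)\le\partial(K)\le Cn$ by the isoperimetric inequality and Ball's reverse inequality [Ba]. In the following statements $L$ is Haar–Siegel random and $n$ exceeds an absolute constant.

**Theorem 1.** *For every convex body $K\subset\mathbb R^n$, with probability at least $1-e^{-\log^4n}$,*
$$\Theta_K(L)\le n\log\partial(K)+120\,n\log\log n .$$

**Theorem 2.** *With probability at least $1-e^{-c\log^2n}$,*
$$\Theta_B(L)\ge\tfrac12 n\log n-7n\log\log n .$$

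**Corollary 3.**

1. *With probability tending to one, $\Theta_B(L)=\frac12n\log n+O(n\log\log n)$.*
2. *$\tau=\tau_\circ=1$.*
3. *Every convex body has a lattice covering of density at most $(1+o(1))n\log n$. The ball has one of density at most $(\frac12+o(1))n\log n$.*

Theorem 2 concerns typical lattices. The order of the optimal sphere covering density remains open, and we do not prove a matching lower bound for general $K$.

**Method.** Theorem 1 requires showing that a random translate of a typical lattice of density $\lambda\asymp n\log n$ misses $K$ with probability about $e^{-\lambda}$. The classical moment formulas handle only $O(n)$ points, which is too few. Instead we start with a translate that misses $K$ and pull $\lambda$ of its points into $K$, one at a time, by small volume-preserving shears. The shears have order $n^2$ degrees of freedom, and their side effects on other points cancel. The $j$th insertion expands Haar measure by a factor of about $\lambda/j$, so the starting set had measure at most about $e^{-\lambda}$.

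The insertion step is a form of size-bias coupling; compare [CGJ]. Klartag [K2] exploited the $n^2$ degrees of freedom of a lattice for packing, and shears are used differently in [LL, OAI].

Throughout, $\ell=\log n$, and $c,C$ are positive absolute constants. Standard facts from convexity, including Borell's lemma and the Rogers–Shephard inequalities, can be found in [BGVV].

## 2. Random lattices

A *random lattice of intensity $\iota$* is a Haar–Siegel lattice rescaled to covolume $1/\iota$. A *grid* is a translate $\Lambda=L+x$. Let $\mu$ be the law of $\Lambda$ when $L$ is random and $x$ is uniform modulo $L$. Note that $L+K=\mathbb R^n$ exactly when every translate of $L$ meets $K$.

For nonnegative $\Psi$, unfolding gives
$$\mathbb E\sum_{y\in\Lambda}\Psi(y,\Lambda)=\iota\int\mathbb E\,\Psi(y,y+L)\,dy. \tag{2.1}$$
Applying the Siegel–Rogers formula [R1, Sch] to differences of points gives, for $k<n$,
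$$\mathbb E\sum_{\substack{y_1,\dots,y_k\in\Lambda\\ \text{linearly independent}}}\Psi(y_1,\dots,y_k)=\iota^k\int\Psi. \tag{2.2}$$
The same formula holds when each $y_i$ comes from a prescribed one of two independent uniform translates of $L$. Almost surely, any two distinct points of $\Lambda$ are linearly independent.

We need a crude estimate that is uniform over translates. Its proof follows [ORW, ORW2]. Put $M=e^{\ell^5}$.

**Lemma 4.** *Let $1\le\iota^{-1/n}\le n^2$. Suppose that $\iota\int|\phi|\le M$ and that $|\phi(y)|\le e^{-|y|}$ for $|y|\ge n^3$. Suppose also that, on $2n^3B$, we have $0<\phi\le M^{-110}$ and $\log\phi$ is $M$-Lipschitz. Then, with probability at least $1-1/M$,*
$$\sup_x\Big|\sum_{y\in L+x}\phi(y)-\iota\int\phi\Big|\le 1/M.$$

*Proof.* We use the following consequence of Dhar and Dvir [DD, Theorem 2.1]. Let $\epsilon,\epsilon'\in(0,1)$, let $p\ge64n/(\epsilon\epsilon')^2$ be prime, and let $E\subset\mathbb F_p^n$ satisfy $|E|p^{h-n}>p^4$. Then, for all but an $\epsilon'$ fraction of the $h$-dimensional subspaces, every coset contains $(1\pm\epsilon)|E|p^{h-n}$ points of $E$. By enlarging smaller sets, the conclusion holds for every $E$ with an extra additive error $2p^5$.

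Take $p\in[M^{20},2M^{20}]$, $h=\lfloor n/2\rfloor$, $\epsilon=M^{-3}$ and $\epsilon'=M^{-6}$. Let $L_0$ be random of intensity $\iota p^{-h}$. Let $L/L_0$ be a uniform $h$-dimensional subspace of $G=p^{-1}L_0/L_0\cong\mathbb F_p^n$. Then $L$ is random of intensity $\iota$ [ORW, Proposition 2.2].

By Siegel's formula, except with probability $2^{-n}$, the shortest nonzero vectors of $L$, $L_0$ and the dual $L_0^*$ have lengths at least $1$, $p^{1/3}$ and $p^{-2/3}$. By transference [Ban], $p^{-1}L_0$ then has covering radius at most $np^{-1/3}\le M^{-6}$.

The points of $p^{-1}L_0\cap\frac32n^3B$ inject into $G$, so $\phi_0=\phi1_{\frac32n^3B}$ defines a function on $G$. Split $\{\phi_0\ge\epsilon p^{-n}\}$ into at most $M^4$ sets, on each of which $\phi_0$ varies by a factor at most $1+\epsilon$. Apply the hashing theorem to each set. Except with probability $M^{-2}$, we get for all $x\in p^{-1}L_0$
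$$\sum_{y\in L+x}\phi_0(y)=(1+O(\epsilon))\,m+O(\epsilon),\qquad m=p^{h-n}\sum_G\phi_0 .$$
Over any $1$-separated set, $\sum_{|y|\ge n^3}e^{-|y|}\le e^{-n}$. Together with the Lipschitz hypothesis, this extends the estimate to $\phi$ and to every $x\in\mathbb R^n$. Averaging over $x$ gives the same estimate for $\iota\int\phi$. The total error is $O(\epsilon M)$. ∎

## 3. Geometry of the body

By affine invariance, we may assume that $K$ has barycenter $0$, attains the minimum defining $\partial(K)$, and is scaled so that $S(K)=|K|$. Then $|K|=\partial(K)^n$. By Petty's theorem [Pe], the outer unit normal $\nu$ satisfies
$$\int_{\operatorname{bd}K}\langle\nu,\theta\rangle^2\,dS=|K|/n\qquad(|\theta|=1). \tag{3.1}$$
For $\rho>0$ put $K_\rho=K+\rho B$ and $K_{-\rho}=\{x:x+\rho B\subset K\}$. The Brunn–Minkowski inequality and the monotonicity of surface area give
$$|K_\rho|\le e^\rho|K|,\qquad |K_{-\rho}|\ge(1-\rho)|K|.$$

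Define
$$\|v\|=\frac1{2|K|}\int_{\operatorname{bd}K}|\langle\nu,v\rangle|\,dS=\frac{|v|\operatorname{vol}_{n-1}(\Pi_{v^\perp}K)}{|K|},$$
where $\Pi$ denotes orthogonal projection. By (3.1), $|v|/(2n)\le\|v\|\le|v|/(2\sqrt n)$. Since $\|v\|\le n$ on $K-K$, we have $K\subset2n^2B$. Moreover,
$$1-\|v\|\le\frac{|K\cap(K+v)|}{|K|}\le e^{-\|v\|}. \tag{3.2}$$
The left inequality follows by integrating over chords parallel to $v$. The right one holds because the middle term is log-concave and has one-sided derivative $-\|v\|$ at $0$ in direction $v$.

Let $X$ be uniform on $K$ and put $|v|_*=|\operatorname{Cov}(X)^{-1/2}v|$. If $|v|_*=6$, Chebyshev's inequality bounds the middle term of (3.2) by $2/9$, so $|v|\ge\sqrt n$. Thus $|v|_*\le6|v|/\sqrt n$ for all $v$. The standard inclusion $\{|v|_*\le1\}\subset K$ now gives $\frac16\sqrt nB\subset K$.

Fix a subspace $F$ of dimension $\lfloor n/2\rfloor$ and put $d=n-\dim F$. Choose a linear map $\pi:\mathbb R^n\to\mathbb R^d$ with kernel $F$ and $\operatorname{Cov}(\pi X)=I/d$. Then
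$$|\pi v|\le|v|_*/\sqrt d\le9|v|/n.$$

Through Section 6 we use
$$\lambda=\log|K|+120n\log\ell\in[n,2n\ell],\qquad \iota=\lambda/|K|,$$
$$r=\ell^{-1},\quad t=\ell^6,\quad R=\ell^{15},\quad T=\ell^{18},\quad s=r/T,\quad\delta=n^{-1/10},\quad K'=K_T\subset2K .$$

**Lemma 5.**

*(a) If $V\subset\mathbb R^d$ is a subspace of dimension at most $3n^{3/4}$, then*
$$\iota\,\big|\{z\in K':\ |\Pi_V\pi z|>\delta/2\ \text{ or }\ \big||\pi z|-1\big|>\delta\}\big|\le e^{-2n^{1/3}}.$$

*(b) If $|v|_*>\ell^{38}$, then $\iota|K'\cap(v-K')|\le e^{-T}$. Also $\iota\,|\{|v|_*\le2\ell^{38}\}|\le(\ell^{39}/\sqrt n)^n$.*

*(c) The set $\mathcal D=\{v\in4(K-K):|\pi v|\le10\delta\}$ satisfies $\iota|\mathcal D|\le e^{-n}$.*

*Proof.* We use Klartag's theorem [K1]: an isotropic log-concave measure in dimension $j\le n$ has Poincaré constant at most $C\ell$ and density at most $(C\sqrt\ell)^j$.

Let $Y$ be uniform on $K'$, and let $\xi$ be a linear functional with $\mathbb E\xi(X)^2=1$. For $\theta=1/(2T+1)$ we have $(1-\theta)K_{-1/2}+\theta K'\subset K$. The set $K_{-1/2}\cap\{\xi\ge-2\}$ has volume at least $|K|/4$. If $K'\cap\{\xi\ge5/\theta\}$ did too, Brunn–Minkowski would give $\mathbb P(\xi(X)\ge3)\ge1/4$, which is false. The same applies to $-\xi$. Hence $\mathbb P(|\xi(Y)|\le5/\theta)\ge1/2$, and log-concavity gives $\mathbb E\xi(Y)^2\le CT^2$.

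A Poincaré inequality implies exponential concentration. So every $\psi$ that is $1$-Lipschitz for $|\cdot|_*$ satisfies
$$\mathbb P(|\psi(Y)-\mathbb E\psi(Y)|>u)\le Ce^{-cu/(T\ell)}. \tag{3.3}$$
Note also that $\iota|K'|\le\lambda e^T$.

(a) Both $|\Pi_V\pi z|$ and $|\pi z|$ are $d^{-1/2}$-Lipschitz. At $Y$, each is within $\delta/4$ of its mean except with probability $\exp(-cn^{2/5}/(T\ell))$. The first mean is at most $CTn^{-1/8}<\delta/4$. Since $|K|\ge e^{-T}|K'|$, the variable $|\pi X|$ is also within $\delta/4$ of the second mean except with probability $e^{-n^{1/3}}$. As $\mathbb E|\pi X|^2=1$ and $|\pi X|\le18n$, that mean is within $\delta/2$ of $1$.

(b) Choose $\xi$ with $\xi(v)=|v|_*$. Half of $K'\cap(v-K')$ lies in $\{\xi\ge|v|_*/2\}$, so (3.3) gives the first claim. The density bound for $X$ gives the second.

(c) By the Rogers–Shephard inequalities, $\Delta=4(K-K)$ has volume at most $16^n|K|$, and the $\pi$-marginal of its uniform measure has density at most $2^n/|\pi\Delta|$. The density bound for $\pi X$ gives $|\pi\Delta|\ge|\pi K|\ge(c/\sqrt{d\ell})^d$. Hence $|\mathcal D|\le32^n(C\delta\sqrt\ell)^d|K|$. ∎

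The next lemma spreads most of $K$ very thinly, using short displacements that are almost invisible in any fixed direction. It uses transport along the heat flow, as in [KM].

**Lemma 6.** *There is a measure $Q$ on pairs $(y,a)\in\mathbb R^n\times F$, of mass at least $(1-5r)|K|$, with these properties.*

1. *The marginal of $y+a$ has density at most $1_{K_{-2r}}$. The marginal of $y$ has a density $w^0\le e^{-t}$.*
2. *$|a|\le R$, and $\int\langle\theta,a\rangle^2dQ\le|K|R^2/n$ for unit vectors $\theta$.*
3. *The conditional mean of $a$ given $\pi y$ is zero.*

*Proof.* Put $\sigma=\ell^7$. Let $\Gamma_\tau$ be the Gaussian with covariance $\epsilon I+\tau\Pi_F$, and let $p_\tau=1_K*\Gamma_\tau$. Let $X_0$ have density $p_0/|K|$. Choose $\epsilon>0$ so small that $\mathbb P(X_0\in K_{-2r})\ge1-3r$. Solve
$$\dot X_\tau=-\tfrac12\nabla_F\log p_\tau(X_\tau),\qquad0\le\tau\le\sigma^2.$$
The vector field is globally Lipschitz, and the heat equation shows that $X_\tau$ has density $p_\tau/|K|$.

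Let $Z$ be standard Gaussian in $F$. By (3.1), $\mathbb E\|Z\|\ge c|K|^{-1}\int|\Pi_F\nu|^2dS\ge c$. The norm $\|\cdot\|$ is $n^{-1/2}$-Lipschitz, so (3.2) and Gaussian concentration give
$$\mathbb E\,p_{\sigma^2}(X_{\sigma^2})=\frac{\int p_{\sigma^2}^2}{|K|}\le\mathbb E\frac{|K\cap(K+\sqrt2\sigma Z)|}{|K|}\le e^{-c\sigma}+e^{-cn}.$$

Define $h_\tau=(dS)*\Gamma_\tau$ and, for a unit $\theta\in F$, $h^\theta_\tau=(\langle\theta,\nu\rangle^2dS)*\Gamma_\tau$. Then $|\nabla p_\tau|\le h_\tau$ and $(\partial_\theta p_\tau)^2\le h_\tau h_\tau^\theta$. Put
$$U=\int_0^{\sigma^2}\frac{h_\tau}{p_\tau}(X_\tau)\,d\tau,\qquad U^\theta=\int_0^{\sigma^2}\frac{h^\theta_\tau}{p_\tau}(X_\tau)\,d\tau,\qquad b=X_0-X_{\sigma^2}\in F.$$
We have $\mathbb EU=\sigma^2$, $\mathbb EU^\theta=\sigma^2/n$, $|b|\le U/2$ and $\langle\theta,b\rangle^2\le UU^\theta$. By Markov's inequality, the event
$$\mathcal A=\{X_0\in K_{-2r},\ U\le R,\ p_{\sigma^2}(X_{\sigma^2})\le e^{-t}\}$$
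has probability at least $1-5r$.

Set $\bar b=\mathbb E[b\mid\mathcal A,\pi X_0]$, $a=b-\bar b$ and $y=X_0-a=X_{\sigma^2}+\bar b$. Let $Q$ be $|K|$ times the law of $(y,a)$ restricted to $\mathcal A$. Adding $\bar b$ translates each fibre of $\pi$, so it preserves the density bound $e^{-t}$. Conditional centering does not increase second moments. All three properties follow. ∎

## 4. Insertion moves and good lattices

Let $\gamma$ be the density of $N(0,s^2I_n)$. Let $\chi:\mathbb R^d\to[0,1]$ be $4$-Lipschitz, equal to $1$ when $\big||u|-1\big|\le\frac14$, and supported in $\frac12\le|u|\le2$. Define
$$q(y,da)=\chi(\pi y)\int_{y'}\gamma(y-y')\,Q(dy',da),\qquad w(y)=q(y,F),\qquad\bar w=w^0*\gamma,$$
$$f(x)=\chi(\pi x)\int\gamma(x-y'-a)\,Q(dy',da).$$
Write $\rho(y)=\operatorname{dist}(y,K)$. By Lemma 6 and the Gaussian tail bound for a half-space,
$$w\le\bar w\le\min\big(e^{-t},e^{-(\rho-R)_+^2/2s^2}\big),\qquad f(x)\le e^{-\operatorname{dist}(x,K_{-2r})^2/2s^2}. \tag{4.1}$$

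The $\pi$-marginal of $\bar w/|K|$ is dominated by the law of $\pi(X+sZ)$, where $Z$ is now standard Gaussian in $\mathbb R^n$. This law is log-concave and centered, with covariance at most $2I/d$. By Lemma 5(a), $\int w\ge(1-6r)|K|$.

Let $\mathbb E_*$ denote expectation under the normalization of $dy\,q(y,da)$. Write $u=\pi y$ and $u^*=u/|u|^2$. Lemma 6 and Borell's lemma give, for unit $\theta$, subspaces $V$ and $j\ge1$,
$$\mathbb E_*[a\mid u]=0,\qquad\mathbb E_*\langle\theta,a\rangle^2\le\frac{2R^2}n,\qquad\mathbb E_*|\Pi_Vu|^{2j}\le(Cj)^{2j}\Big(\frac{\dim V}n\Big)^j. \tag{4.2}$$

The shear
$$g_{y,a}(z)=z+a\langle u^*,\pi z\rangle$$
has determinant one, preserves $\pi$, and sends $y$ to $y+a$. Put $W(\Lambda)=\sum_{y\in\Lambda}w(y)$ and $N(\Lambda)=\sum_{x\in\Lambda}f(x)$. For every $G\ge0$,
$$\int\sum_{y\in\Lambda}\int G(g_{y,a}\Lambda)\,q(y,da)\,d\mu(\Lambda)=\int GN\,d\mu. \tag{4.3}$$
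Indeed, by (2.1) and the $SL_n(\mathbb R)$-invariance of the law of $L$, both sides equal $\iota\int f(x)\,\mathbb EG(x+L)\,dx$.

A *test monomial* is a monomial $P$ of degree at most $4\ell$ in the coordinates of $(a,u,u^*)$. There are at most $e^{5\ell^2}$ of them. Put $\phi_P(y)=\int P\,q(y,da)$. Separating the factors involving $a$ from the others, we can write
$$\phi_P(y)=G_P(\pi y)\,(\psi_P*\gamma)(y),\qquad|\psi_P|\le w^0, \tag{4.4}$$
where $G_P$ is supported in $\operatorname{supp}\chi$ and has supremum and Lipschitz constant at most $e^{\ell^2}$.

Put $J=\lceil\ell^3\rceil$. Call $L$ *good* if the following hold for every translate $\Lambda$ of $L$.

* **(G1)** $\sum_{y\in\Lambda}e^{-2\rho(y)}\le e^t$ and $\sum_{y\in\Lambda}\bar w(y)\le2\lambda$.
* **(G2)** $|\sum_\Lambda\phi-\iota\int\phi|\le2/M$ for every $\phi(y)=(\pi y)^\beta\,\partial^\alpha\phi_P(y)$, where $P$ is a test monomial, the derivatives are along $F$, and $|\alpha|=|\beta|<J$.
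* **(G3)** $L\cap\mathcal D=\{0\}$.

**Lemma 7.** *$L$ is good with probability at least $1-M^{-1/2}$.*

*Proof.* For (G1), apply Lemma 4 to $e^{-t-2\rho}$ and to $\bar w$, noting that $\int e^{-2\rho}\le2|K|$.

There are at most $e^{3\ell^4}$ functions in (G2). Differentiating $\gamma$ in (4.4) shows that on $2n^3B$ each satisfies $|\phi|,|\nabla\phi|\le n^{CJ}\bar w\le M^{1/2}\bar w$. Also $|\nabla\bar w|\le n^4\bar w$ there. So Lemma 4 applies to $2M^{1/2}\bar w$ and $2M^{1/2}\bar w+\phi$; Gaussian decay gives the tail hypothesis. Subtract the two estimates.

Finally, (G3) follows from Siegel's formula and Lemma 5(c). ∎

## 5. Points that move together

Put $\Lambda^\circ=\{z\in\Lambda\cap K':|\pi z|\le2\}$. Under (G1), $|\Lambda^\circ|\le e^{3T}$. Say that $y$ *touches* $z$ if $|\langle\pi y,\pi z\rangle|>\delta$. These are the points that the insertion of $y$ moves appreciably.

If $\Lambda=-\Lambda$, inserting $y$ necessarily moves $-y$ as well. To account for this, put $m(\Lambda)=2$ if $\Lambda+\Lambda$ contains a vector $v$ with $|v|_*\le\ell^{38}$, and $m(\Lambda)=1$ otherwise.

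**Lemma 8.** *Outside a set of $\mu$-measure $e^{-n\ell^2}$, every translate $\Lambda$ of a good lattice admits subspaces $V,V'\subset\mathbb R^d$, with $\dim V\le3n^{3/4}$ and $\dim V'\le n/\ell^4$, such that any $y$ satisfying*
$$y\in\Lambda^\circ,\qquad|\pi y|\ge\tfrac12,\qquad|\Pi_V\pi y|\le\delta/2,\qquad\pi y\notin V' \tag{5.1}$$
*touches at most $m(\Lambda)$ points of $\Lambda^\circ$, including itself.*

We call such grids *regular*.

*Proof.* Build a list of points of $\Lambda^\circ$ whose $\pi$-images are linearly independent, and let $V$ be the span of these images. As long as independence can be preserved, append either

* a point in the exceptional set of Lemma 5(a) for the current $V$, or
* two points that touch each other.

By Lemma 5(a), the possible choices in a move have intensity measure at most $e^{-n^{1/3}}$. For a pair $(y,z)$, use the line spanned by $\pi y$ and the bound $\iota|K'|\le\lambda e^T$. By (2.2), the probability that $\lceil n^{3/4}\rceil$ moves are possible is at most $(2e^{-n^{1/3}})^{n^{3/4}}$. Discard this event and let $V$ be the final span.

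Suppose $y$ satisfies the first three conditions of (5.1) and touches some $z\in\Lambda^\circ$ with $z\ne y$. Then neither $\pi y$ nor $\pi z$ lies in $V$. As no move is possible, both have norm $1\pm\delta$, both have $V$-component at most $\delta/2$, and their $V^\perp$-components are parallel. Hence $|\pi(z-y)|\le5\delta$ or $|\pi(z+y)|\le5\delta$.

The first alternative contradicts (G3). In the second, $v=y+z$ lies in $(\Lambda+\Lambda)\cap4K$ and has $|\pi v|\le5\delta$. Since $\Lambda+\Lambda$ is a coset of $L$, (G3) shows that there is at most one such $v$. Thus $y$ touches only itself and possibly $v-y$.

If $m(\Lambda)=2$, or if no such pair $y,z$ exists, take $V'=0$. Otherwise $|v|_*>\ell^{38}$, and we let $V'$ be the span of $\pi(\Lambda\cap K'\cap(v-K'))$. Suppose $\dim V'>n/\ell^4$. Then the pair $y,z$ extends to a linearly independent family by adding $k=\lfloor n/\ell^4\rfloor-2$ points of $\Lambda\cap K'\cap(y+z-K')$. By (2.2) and Lemma 5(b), this has probability at most $(\lambda e^T)^2e^{-Tk}$. ∎

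## 6. Filling a hole

Define a Markov chain on grids. From $\Lambda_j$, choose $y\in\Lambda_j$ and $a\in F$ with probability $q(y,da)/W(\Lambda_j)$, and set $\Lambda_{j+1}=g_{y,a}\Lambda_j$. If $\Lambda_0=\Lambda$, then
$$\Lambda_j=\{z+A_j\pi z:z\in\Lambda\},\qquad A_j=\sum_{i\le j}a_i(u_i^*)^{\mathsf T}.$$
We label points by their original positions $z\in\Lambda$. Put $\lambda'=(1-7r)\lambda$.

**Proposition 9.** *Let $\Lambda$ be regular and disjoint from $K_{-r}$, and let $k\le\lambda$. With probability at least $1/2$, for all $j\le k$,*
$$W(\Lambda_j)\ge\lambda',\qquad N(\Lambda_j)\le m(\Lambda)j+1,\qquad\|A_j\|_{\rm op}\le\ell^2R. \tag{6.1}$$

*Proof.* Call time $j$ *controlled* if:

* (i) $\|A_j\|_{\rm op}\le\ell^2R$;
* (ii) the label chosen at step $j$, if $j\ge1$, satisfies (5.1);
* (iii) $|\sum_{\Lambda_j}\phi_P-\iota\int\phi_P|\le e^{-\ell^3}$ for every test monomial $P$.

Time $0$ is controlled by (G2). Freeze the chain at the first uncontrolled time. Increments of $A_j$ have norm at most $2R$, so always $\|A_j\|_{\rm op}\le2\ell^{17}$.

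Labels with $|\pi z|>2$ never contribute to $f$ or any $\phi_P$, and we ignore them. Call the remaining labels outside $\Lambda^\circ$ *far*. They have $\rho(z)>T$, so (4.1) and (G1) give, at all times,
$$\sum_{z\text{ far}}\big(\bar w^{1/2}+f\big)(z+A_j\pi z)\le e^{-T}. \tag{6.2}$$

**Step 1: conditions (i) and (ii).** After a controlled time, the conditional expectation of each test monomial at the next step is within $e^{-\ell^3/2}$ of its value under $\mathbb E_*$. This error is negligible for polynomials whose coefficients have absolute sum $e^{O(\ell^2)}$.

Apply (4.2) with $j=\lceil\ell\rceil$ and Markov's inequality. The events $|\Pi_Vu|>\delta/2$ and $u\in V'$ each have conditional probability at most $n^{-10}$. The same bound holds for touching any fixed $z\in\Lambda^\circ$, by using the line spanned by $\pi z$. With (6.2), this shows that (ii) fails at some time with probability $o(1)$.

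The increment $\Delta=a(u^*)^{\mathsf T}$ has conditional mean of norm at most $n^{-10}$. The conditional expectations of $\Delta\Delta^{\mathsf T}$ and $\Delta^{\mathsf T}\Delta$ have norm at most $CR^2/n$.

The matrix Freedman inequality [Tr] says that a matrix martingale whose two dimensions sum to $n$, with increments bounded by $b$ and both predictable variations bounded by $v$, reaches norm $x$ with probability at most $n\exp(-x^2/(2v+2bx/3))$. Here $b=4R$ and $v=CR^2\ell$. So (i) fails with probability at most $ne^{-c\ell^2}$.

**Step 2: untouched points barely move in any fixed direction.** For $z\in\Lambda^\circ$, let $D_j(z)=A_j\pi z$ if none of the labels chosen up to time $j$ touches $z$, and $D_j(z)=0$ otherwise. We claim that for every unit $\theta$,
$$\mathbb E\exp\big(n^{1/20}|\langle\theta,D_j(z)\rangle|\big)\le4. \tag{6.3}$$
Consider
$$\xi_i=\langle\theta,a_i\rangle\langle u_i^*,\pi z\rangle\,1\{|\langle u_i,\pi z\rangle|\le\delta\},$$
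set to zero after freezing. Then $|\langle\theta,D_j(z)\rangle|\le|\sum_{i\le j}\xi_i|$ and $|\xi_i|\le4R\delta$. By Step 1, the conditional mean of $\xi_i$ is at most $n^{-9}$ in absolute value. By Cauchy–Schwarz and (4.2), its conditional second moment is at most
$$(CR^4/n)^{1/2}(C/n^2)^{1/2}\le CR^2n^{-3/2}.$$
Using $e^x\le1+x+x^2$ for $|x|\le1$, and $j\le2n\ell$, we get $\mathbb E\exp(\pm n^{1/20}\sum_{i\le j}\xi_i)\le2$. This proves (6.3).

**Step 3: condition (iii).** Fix $P$ and $j$. For $D\in F$, let $\operatorname{Rem}(z,D)$ be the remainder of the Taylor expansion of $\phi_P(z+D)$ about $z$ after the terms of degree less than $J$.

With $D=A_j\pi z$, the Taylor polynomial is a linear combination of the functions in (G2), with coefficients of absolute sum at most $n^{3J}$. Its terms of positive degree integrate to zero, because $\pi$ is constant along $F$. Therefore
$$\Big|\sum_{\Lambda_j}\phi_P-\iota\int\phi_P\Big|\le\frac{2n^{3J}}M+\sum_{z\in\Lambda}|\operatorname{Rem}(z,A_j\pi z)|. \tag{6.4}$$

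By (4.4), $\phi_P$ is entire along each fibre of $\pi$. The tensor $\Xi_i(z)=s^i\nabla_F^i\phi_P(z)$ is $G_P(\pi z)$ times the $i$th Hermite coefficient of $Z\mapsto\psi_P(z+sZ)$, restricted to $F$. By Gaussian hypercontractivity, projection onto Hermite degree $i$ has norm at most $(p-1)^{i/2}$ from $L^{p/(p-1)}$ to $L^2$, for $p\ge2$. Since $|\psi_P|\le w^0\le1$,
$$\|\Xi_i(z)\|_{HS}\le e^{\ell^2}\sqrt{i!}\;p^{i/2}\,\bar w(z)^{1-1/p}. \tag{6.5}$$

Taking $p=2$ gives
$$|\operatorname{Rem}(z,A_j\pi z)|\le e^{\ell^2}\big(\bar w(z+A_j\pi z)+n^J\bar w(z)^{1/2}\big).$$
If (ii) has not failed, at most $2k$ points of $\Lambda^\circ$ have been touched. By (4.1) and (6.2), these points and the far points contribute at most $e^{-t/3}$ to (6.4).

The other points contribute at most $\sum_{z\in\Lambda^\circ}|\operatorname{Rem}(z,D_j(z))|$. Put $D=D_j(z)/s$ and let $D'$ be an independent copy. Since $|D'|\le4\ell^{36}$, (6.3) gives $\mathbb E\exp(n^{1/25}|\langle D,D'\rangle|)\le4$. Consequently,
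$$\mathbb E\langle\Xi_i,D^{\otimes i}\rangle^2=\langle\Xi_i\otimes\Xi_i,\mathbb ED^{\otimes2i}\rangle\le\|\Xi_i\|_{HS}^2\big(\mathbb E\langle D,D'\rangle^{2i}\big)^{1/2}\le2^{i+1}i!\,n^{-i/25}\|\Xi_i\|_{HS}^2 .$$
Now use (6.5) with $p=3T$:
$$\mathbb E|\operatorname{Rem}(z,D_j(z))|\le2e^{\ell^2}\bar w(z)^{1-1/p}\sum_{i\ge J}(2pn^{-1/25})^{i/2}\le n^{-J/100}\,\bar w(z)^{1-1/p}.$$
By Hölder's inequality, (G1) and $|\Lambda^\circ|\le e^{p}$, we have $\sum_{\Lambda^\circ}\bar w^{1-1/p}\le2e\lambda$. The expected total remainder is thus at most $e^{-c\ell^4}$.

Markov's inequality and a union bound over $P$ and $j$ now show, with Step 1, that all times are controlled with probability $1-o(1)$. Condition (iii) with $P=1$ then gives $W(\Lambda_j)\ge\lambda'$.

**Step 4: untouched points stay outside.** Every $z\in\Lambda^\circ$ is at distance at least $r$ from $K_{-2r}$. Let $\theta_z$ be the unit vector pointing to $z$ from its nearest point in that body. By (6.3) and $|\Lambda^\circ|\le e^{3T}$, with probability $1-o(1)$ we have $|\langle\theta_z,D_j(z)\rangle|\le r/2$ for all $z$ and $j$.

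By convexity, untouched points then stay at distance at least $r/2$ from $K_{-2r}$. By (4.1), they contribute at most $e^{3T-T^2/8}$ to $N(\Lambda_j)$. Far points contribute at most $e^{-T}$. At most $m(\Lambda)j$ points are touched, and each contributes at most $1$. ∎

### Proof of Theorem 1

For $m\in\{1,2\}$, let $\mathcal V_m$ be the set of regular grids that miss $K_{-r}$ and have $m(\Lambda)=m$. Start the chain from the measure $\mu|_{\mathcal V_m}$. Let $\mu_j$ be the distribution of $\Lambda_j$, restricted to paths satisfying (6.1) up to time $j$. Applying (4.3) to $G\cdot1\{N\le mj+1\}$ gives, by induction,
$$\mu_j\le\Big(\prod_{i=1}^j\frac{mi+1}{\lambda'}\Big)\mu .$$
For $k=\lfloor\lambda'/m\rfloor$, the product up to $k$ is at most $(k+1)!/k^k\le n^2e^{-\lambda'/m}$. By Proposition 9, $\mu_k$ has mass at least $\frac12\mu(\mathcal V_m)$.

When $m=2$, the set $\Lambda_k+\Lambda_k$ contains a vector $v+A_k\pi v$ of $|\cdot|_*$-norm at most $2\ell^{38}$. The map $\Lambda\mapsto\Lambda+\Lambda$ preserves $\mu$. So by Lemma 5(b), $\mu_k$ is then supported on a set of measure at most $(\ell^{39}/\sqrt n)^n$.

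Including the exceptional set of Lemma 8, the translates of good lattices that miss $K_{-r}$ have measure at most
$$\varepsilon=2n^2\Big(e^{-\lambda'}+(\ell^{39}/\sqrt n)^ne^{-\lambda'/2}\Big)+e^{-n\ell^2}.$$

Now suppose $L$ is good and some translate $\Lambda$ misses $K$. By (G1),
$$\mathbb P\big((\Lambda+sZ)\cap K_{-r}\ne\emptyset\big)\le\sum_{z\in\Lambda}e^{-(\rho(z)+r)^2/2s^2}\le e^{t-T^2/2}.$$
Thus the vectors $v$ with $|v|\le\sqrt n/13$ and $(\Lambda+v)\cap K_{-r}=\emptyset$ have $\gamma$-measure at least $1/2$, and hence volume at least $s^n$. They are distinct modulo $L$, since $\frac16\sqrt nB\subset\mathcal D$. So at least a fraction $s^n/|K|$ of the translates of $L$ miss $K_{-r}$. It follows that
$$\mathbb P(L\text{ is good and }L+K\ne\mathbb R^n)\le\ell^{19n}|K|\,\varepsilon .$$
We have $|K|e^{-\lambda'}\le C^n\ell^{-120n}$. Since $|K|\le(Cn)^n$, also $|K|n^{-n/2}e^{-\lambda'/2}\le C^n\ell^{-60n}$. The last probability is therefore at most $e^{-n}$. Lemma 7 completes the proof. ∎

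## 7. Proof of Theorem 2

We combine a second moment estimate with concentration, as in [Fr], for a small Gaussian deformation of the ball. Notation from Sections 3–6 is now reset. Let $\Phi$ be the standard normal distribution function, and put
$$\lambda=\tfrac12n\ell-6n\log\ell,\qquad\iota|B|=\lambda e^{-\ell^2/2},\qquad T=\ell^5,\qquad k=\lceil n^{1/10}\rceil .$$
Let $L_0$ be random of intensity $\iota$. For $y\ne0$ define
$$u_y=\frac y{|y|},\quad s_y=n\log|y|,\quad\bar s_y=\max(s_y,T),\quad b_y=\frac n{2\ell}\big(1-|y|^{-2}\big).$$
Under $\iota\,dy$, the direction $u_y$ is uniform and $s_y$ has density $\lambda e^{s-\ell^2/2}$. For $0\le s_y\le n^{0.6}$, we have $b_y=(s_y/\ell)(1+O(s_y/n))$.

Let $A$ be an independent standard Gaussian in the space of symmetric traceless matrices, with the Hilbert–Schmidt inner product. The unit vectors $v_y=\sqrt{n/(n-1)}\,(u_yu_y^{\mathsf T}-I/n)$ satisfy
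$$\kappa_{yz}:=\langle v_y,v_z\rangle=\frac{n\langle u_y,u_z\rangle^2-1}{n-1}.$$
For $G=I+2\ell A/\sqrt{n(n-1)}$ we have
$$\langle Gy,y\rangle=1+\frac{2\ell}n|y|^2\big(\langle A,v_y\rangle+b_y\big). \tag{7.1}$$

Except with probability $e^{-c\ell^2}$, we have $\|A\|_{\rm op}\le3\sqrt n$ and $\operatorname{tr}A^2=n^2/2+O(n\ell)$. Then $G$ is positive definite and $\log\det G=-\ell^2+O(n^{-1/3})$. Given such an $A$, the rescaled lattice $G^{1/2}L_0$ is Haar–Siegel distributed. It therefore suffices to find, with probability $1-e^{-c\ell^2}$, a translate of $L_0$ that misses
$$\mathcal E=\{y:\langle Gy,y\rangle<1-1/(n\ell)\},$$
because $\iota|\mathcal E|\ge\lambda-n$.

### 7.1. Typical grids

A *close pair* consists of distinct points $y,z$ with $n\langle u_y,u_z\rangle^2>k$. A *bad block* consists of disjoint $k$-element sets $I,I'$, where $I$ has no close pair and
$$\Big|\frac1k\sum_{y\in I}n\langle u_y,u_z\rangle^2-1\Big|>n^{-0.01}\qquad\text{for all }z\in I'. \tag{7.2}$$
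A set is *scattered* if it contains no close pair and no bad block.

For independent uniform directions, a pair is close with probability at most $2e^{-k/2}$. If $I$ has no close pair, $\sum_Iu_yu_y^{\mathsf T}$ has trace $k$ and norm at most $2$. By Bernstein's inequality for Gaussian quadratic forms, a block is therefore bad with probability at most $\exp(-ckn^{0.08})$.

Put $S_\Lambda=\{y\in\Lambda:s_y\le T\}$; the region $\{s_y\le T\}$ has intensity measure at most $e^T$. Call a translate $\Lambda$ of $L_0$ *typical* if:

* **(T1)** $L_0\cap\frac14B=\{0\}$; all $y\in\Lambda$ have $s_y\ge\ell^2/3$; $\sum_\Lambda e^{-2s_y}\le1$; and $|\sum_{S_\Lambda}\Phi(-b_y)-\lambda|\le\sqrt n$.
* **(T2)** Whenever $I\subset\Lambda$ and $\sum_I\bar s_y\le2n/\ell$, the Gram matrix of $(u_y)_{y\in I}$ is within $1/10$ of the identity in operator norm.
* **(T3)** $S_\Lambda$ is scattered.

**Lemma 10.** *A random grid is typical with probability at least $1-e^{-c\ell^2}$.*

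*Proof.* The first three parts of (T1) follow from first moments. For the fourth, use $\int\Phi(-s/\ell)e^{s-\ell^2/2}ds=1$. The sum restricted to $\ell^2/3\le s_y\le T$ has mean $\lambda+O(\ell T^3)$. By (2.2), its variance is at most $\lambda e^{-c\ell^2}$. Apply Chebyshev's inequality.

A minimal set violating (T2) is almost surely linearly independent. This is clear for two points. For three or more, dropping the smallest coefficient of a dependence gives a smaller set with a Gram eigenvalue at most $1/2$. Any $j\le2n/\ell$ independent uniform directions violate the Gram bound with probability at most $e^{-cn}$. Hence (2.2) bounds the probability that (T2) fails by
$$e^{4n/\ell-cn}\sum_{j\ge1}\Big(\iota\int e^{-2\bar s_y}dy\Big)^j\le e^{-cn/2}.$$

For (T3), a first moment excludes close pairs. Any $2k$ points of $S_\Lambda$ are then linearly independent, so (2.2) excludes bad blocks. ∎

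Call two typical translates $\Lambda,\Lambda'$ *compatible* if $S_\Lambda\cup S_{\Lambda'}$ can be made scattered by deleting at most $n^2$ points.

**Lemma 11.** *Two independent uniform translates of the random lattice $L_0$ are typical but incompatible with probability at most $2(\ell^5/\sqrt n)^n$.*

*Proof.* Applying (T2) to sets of size $\lfloor n/\ell^6\rfloor$ shows that, for typical $\Lambda$ and every unit vector $e$,
$$\#\{y\in S_\Lambda:|\langle u_y,e\rangle|\ge\ell^4/\sqrt n\}<n. \tag{7.3}$$

Build a linearly independent list of points of $S_\Lambda\cup S_{\Lambda'}$, with span $V$. As long as independence can be preserved, append a close pair, a bad block, or a pair with $n\langle\Pi_{V^\perp}u_y,u_z\rangle^2>k$. A move adding $j$ points has intensity measure at most $\exp(-jn^{0.07})$. By (2.2), the process ends with $\dim V\le n^{0.95}$, except with probability $\exp(-n^{1.01})$.

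We also discard the event that $\Lambda'-\Lambda$ or $\Lambda'+\Lambda$ contains a vector shorter than $\ell^5/\sqrt n$. It has probability at most $(\ell^5/\sqrt n)^n$.

Delete all points with $|\Pi_Vu_y|>1/20$. Applying (7.3) to an orthonormal basis of $V$ shows that there are at most $2n^{1.95}$ of them.

Suppose two remaining points $y,z$ are linearly dependent modulo $V$. Then $v=z\mp y$ has length at most $1/8$ for one choice of sign. By (T2) they come from different grids, say $y\in\Lambda$ and $z\in\Lambda'$. By (T1), each sign allows at most one vector $v$. Since $\big||z|^2-|y|^2\big|\le3T/n$ and $|v|\ge\ell^5/\sqrt n$, we get
$$|\langle u_y,v/|v|\rangle|\ge|v|/3\ge\ell^4/\sqrt n.$$
By (7.3), deleting at most $2n$ more points removes all such pairs.

As no move is possible, the remaining set has no close pair. Any $2k$ of its points have a diagonally dominant Gram matrix after projection to $V^\perp$, so they are independent modulo $V$. Thus no bad block remains either. ∎

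### 7.2. A Gaussian estimate

Put $\tau_1=1-n^{-10}$. For a finite set $U$, define the smoothed indicator
$$Y_U=\prod_{y\in U}\Phi\Big(n^5\big(b_y+\sqrt{\tau_1}\,\langle A,v_y\rangle\big)\Big).$$

**Lemma 12.** *Let $U$ be scattered, with $|U|\le2e^{2T}$. For any thresholds $b_y\ge\ell/4$ satisfying $\sum_U\Phi(-b_y)\le3\lambda$,*
$$\log\mathbb EY_U=-\sum_{y\in U}\Phi(-b_y)+O(n^{0.995}).$$

*Proof.* We first show that for nonnegative weights $\omega$ on $U$,
$$(n-1)\Big|\sum_{y\ne z}\omega_y\omega_z\kappa_{yz}\Big|\le n^{-0.01}\|\omega\|_1^2+2k^3\|\omega\|_1\|\omega\|_\infty. \tag{7.4}$$
Sample $y_1,\dots,y_k,z$ independently with probabilities proportional to $\omega$. For each $k$-element set $I$, fewer than $k$ points outside $I$ satisfy the inequality in (7.2). So, except with probability $2k^2\|\omega\|_\infty/\|\omega\|_1$, the samples are distinct and the average of $(n-1)\kappa_{y_iz}$ has absolute value at most $n^{-0.01}$. Always $(n-1)|\kappa_{yz}|1_{y\ne z}\le k$. Taking expectations gives (7.4).

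For $0\le\tau\le\tau_1$ put
$$\zeta_y=\frac{b_y+\sqrt\tau\langle A,v_y\rangle}{\sqrt{1-\tau}},\qquad h_y=-\log\Phi(\zeta_y),\qquad H=\sum_Uh_y,\qquad\Psi(\tau)=\mathbb Ee^{-H}.$$
Each factor $\Phi((b_y+x)/\sqrt{1-\tau})$ solves the backward heat equation in $x$. Gaussian integration by parts therefore gives
$$\Psi'(\tau)=\frac1{2(1-\tau)}\,\mathbb E\Big[e^{-H}\sum_{y\ne z}\omega_y\omega_z\kappa_{yz}\Big],\qquad\omega_y=\frac{\Phi'(\zeta_y)}{\Phi(\zeta_y)}.$$
The Mills ratio estimates give $\omega_y\le C\sqrt{h_y}$ and $\omega_y\le Ch_y\sqrt{\log(e+1/h_y)}$. Splitting at $h_y=e^{-4T}$, we obtain
$$\|\omega\|_1\le C\sqrt T(H+n),\qquad\|\omega\|_\infty\le C(H+n)/\sqrt n.$$
Use (7.4) and the concavity of $x(n-\log x)^2$ on $(0,1]$:
$$|\Psi'|\le\frac{CTn^{-1.01}}{1-\tau}\,\mathbb E\big[e^{-H}(n+H)^2\big]\le\frac{CTn^{-1.01}}{1-\tau}\,\Psi\,(n-\log\Psi)^2 .$$
Thus $(n-\log\Psi)^{-1}$ changes by at most $CT\ell n^{-1.01}$ on $[0,\tau_1]$. Since $-\log\Psi(0)=\sum_U\Phi(-b_y)+o(1)=O(n\ell)$ and $\Psi(\tau_1)=\mathbb EY_U$, the lemma follows. ∎

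### 7.3. A hole after a small perturbation

For typical $\Lambda$, write $Y_\Lambda=Y_{S_\Lambda}$. Then $\mathbb EY_\Lambda=e^{-\lambda+O(n^{0.995})}$. Let $\mathcal H_\Lambda$ be the set of $A$ such that, for $y\in\Lambda$,
$$\langle A,v_y\rangle+b_y\ge\begin{cases}-1/n,&s_y\le T,\\ b_y/2,&T<s_y\le n^{0.6}.\end{cases}$$
We claim that
$$\mathbb E[Y_\Lambda1_{\mathcal H_\Lambda}]\ge\tfrac12\mathbb EY_\Lambda. \tag{7.5}$$

A violation of the first kind forces $Y_\Lambda\le e^{-n^7}$, which is negligible. For the second kind, tilt the law of $A$ by the log-concave function $Y_\Lambda$. Under the tilted law, each $\langle A,v_y\rangle$ is subgaussian about its mean with variance proxy $1$. By integration by parts, the mean of $A$ is $\sum_{z\in S_\Lambda}\bar\omega_zv_z$, where
$$\bar\omega_z=\sqrt{\tau_1}\,\partial_{b_z}\log\mathbb EY_\Lambda\ge0.$$

Lower all thresholds by $\ell^{-2}$. The terms $\Phi(-b_z)$ with $s_z\le10\ell^2$ at most double, and the others remain below $e^{-2s_z}$. By Lemma 12, the new value of $\log\mathbb EY_\Lambda$ is at least $-3\lambda$. This function of the thresholds is nonpositive and, by Prékopa's theorem, concave. Hence $\sum\bar\omega_z\le3\lambda\ell^2$.

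Since $\kappa_{yz}\ge-1/(n-1)$, the tilted mean of $\langle A,v_y\rangle$ is at least $-2\ell^3$. For $T<s_y\le n^{0.6}$, this is at least $-b_y/4$. A violation at $y$ therefore has tilted probability at most $e^{-b_y^2/32}\le e^{-3s_y}$. Summing with (T1) proves (7.5).

By Lemmas 10 and 11 and Markov's inequality, with probability $1-e^{-c\ell^2}$ at least half the translates of $L_0$ are typical, and the incompatible typical pairs have measure at most $(\ell^6/\sqrt n)^n=e^{-\lambda}$. Fix such an $L_0$ and set
$$\mathcal Z(A)=\int_{\Lambda\text{ typical}}Y_\Lambda1_{\mathcal H_\Lambda}\,d\Lambda,$$
using the uniform probability measure on its translates.

By (7.5), $\mathbb E\mathcal Z\ge e^{-\lambda-Cn^{0.995}}$. Deleting $n^2$ points changes $\sum\Phi(-b_y)$ by $o(1)$. So for compatible pairs, Lemma 12 gives $\mathbb EY_\Lambda Y_{\Lambda'}\le e^{-2\lambda+Cn^{0.995}}$. For the other pairs use $Y_{\Lambda'}\le1$. Thus $\mathbb E\mathcal Z^2\le e^{-2\lambda+Cn^{0.995}}$, and
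$$\mathbb P(\mathcal Z>0)\ge e^{-Cn^{0.995}}.$$
By Gaussian concentration, with probability at least $1-e^{-\sqrt n}$ there are a typical $\Lambda$ and an $A'\in\mathcal H_\Lambda$ with $\|A-A'\|_{HS}\le n^{0.498}$.

### 7.4. Repairing the hole

We compensate for $A-A'$ by a translation, using an iteration in the style of [CT]. Consider the points $y\in\Lambda$ with $s_y\le n^{0.6}$. Put
$$e_y=2\ell\,|\langle A-A',v_y\rangle|,\qquad m_y=n^{-0.001}\bar s_y,\qquad\mathcal N(e)=\max_{I:\ \sum_I\bar s_y\le n/\ell}\Big(\sum_Ie_y^2\Big)^{1/2}.$$
For such sets $I$, (T2) and Schur's product theorem bound the norm of the Gram matrix of $(v_y)_{y\in I}$ by $2$. Hence $\mathcal N(e)\le\Delta:=3\ell n^{0.498}$.

Start with $e^{(1)}=e$. Given $e^{(j)}$ with $\mathcal N(e^{(j)})\le9^{1-j}\Delta$, let
$$I_j=\{y:e_y^{(j)}>2^{-j}m_y\}.$$
Any subset of $I_j$ with $\sum\bar s_y\le n/\ell$ in fact has $\sum\bar s_y\le\sum\bar s_y^2\le4n^{0.002}\Delta^2\le n^{0.999}$. Since each $\bar s_y\le n^{0.6}$, adding points one at a time shows that $I_j$ itself satisfies this bound.

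By (T2), there is a vector $w_j=\sum_{I_j}c_yu_y$ with $\langle w_j,u_y\rangle=e_y^{(j)}$ on $I_j$ and $\|c\|_2\le\frac{10}9\mathcal N(e^{(j)})$. Put $e_y^{(j+1)}=|\langle w_j,u_y\rangle|1_{y\notin I_j}$. Applying (T2) to unions $I\cup I_j$ gives
$$\mathcal N(e^{(j+1)})\le\|c\|_2/10\le\mathcal N(e^{(j)})/9.$$
For every $y$ under consideration,
$$\langle w_j,u_y\rangle\ge e_y^{(j)}-e_y^{(j+1)}-2^{-j}m_y.$$
So $w=\sum_jw_j$ satisfies $|w|\le C\Delta$ and $\langle w,u_y\rangle\ge e_y-m_y$.

Take $v=G^{-1}w/n$, so that $|v|\le n^{-1/2}$. By (7.1), for $s_y\le n^{0.6}$,
$$\langle G(y+v),y+v\rangle\ge1+\frac{2|y|}n\Big(\ell|y|\big(\langle A',v_y\rangle+b_y\big)-m_y\Big).$$
If $s_y\le T$, the bracket is at least $-1/(4\ell)$. If $T<s_y\le n^{0.6}$, it is positive. Finally, if $s_y>n^{0.6}$, then $|y|\ge1+n^{-0.4}$ while $\|G-I\|_{\rm op}\le C\ell/\sqrt n$, so again $y+v\notin\mathcal E$.

Thus $\Lambda+v$ misses $\mathcal E$, which proves Theorem 2. ∎

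## References

* [Ba] K. Ball, Volume ratios and a reverse isoperimetric inequality, *J. London Math. Soc.* 44 (1991).
* [Ban] W. Banaszczyk, New bounds in some transference theorems in the geometry of numbers, *Math. Ann.* 296 (1993).
* [BGVV] S. Brazitikos, A. Giannopoulos, P. Valettas, B.-H. Vritsiou, *Geometry of Isotropic Convex Bodies*, AMS, 2014.
* [BG+] B. Bukh, J. Gao, X. Liu, O. Pikhurko, S. Sun, Covering large-dimensional Euclidean spaces by random translates of a given convex body, arXiv:2510.25685.
* [CT] E. Candès, T. Tao, Decoding by linear programming, *IEEE Trans. Inform. Theory* 51 (2005).
* [CGJ] N. Cook, L. Goldstein, T. Johnson, Size biased couplings and the spectral gap for random regular graphs, *Ann. Probab.* 46 (2018).
* [CFR] H. S. M. Coxeter, L. Few, C. A. Rogers, Covering space with equal spheres, *Mathematika* 6 (1959).
* [DD] M. Dhar, Z. Dvir, Linear hashing with $\ell_\infty$ guarantees and two-sided Kakeya bounds, *TheoretiCS* (2024), article 8.
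* [Du] I. Dumer, Covering spheres with spheres, *Discrete Comput. Geom.* 38 (2007).
* [Fr] A. Frieze, On the independence number of random graphs, *Discrete Math.* 81 (1990).
* [KM] Y.-H. Kim, E. Milman, A generalization of Caffarelli's contraction theorem via (reverse) heat flow, *Math. Ann.* 354 (2012).
* [K1] B. Klartag, Logarithmic bounds for isoperimetry and slices of convex sets, *Ars Inveniendi Analytica* (2023); arXiv:2303.14938.
* [K2] B. Klartag, Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid, *Invent. Math.* (2026); arXiv:2504.05042.
* [LL] H. Li, X. Liu, Nearly sharp bounds for lattice coverings by convex bodies, arXiv:2607.28429.
* [Lu] B. Lund, Two-sided linear hashing and quadratic density bounds for smooth lattice coverings, arXiv:2609.20351.
* [OAI] OpenAI, A single-lattice covering bound of order $n\log n$, preprint, September 2026, github.com/openai/math.
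* [ORW] O. Ordentlich, O. Regev, B. Weiss, New bounds on the density of lattice coverings, *J. Amer. Math. Soc.* 35 (2022), 295–308.
* [ORW2] O. Ordentlich, O. Regev, B. Weiss, Bounds on the density of smooth lattice coverings, arXiv:2311.04644.
* [Pe] C. M. Petty, Surface area of a convex body under affine transformations, *Proc. Amer. Math. Soc.* 12 (1961).
* [R1] C. A. Rogers, Mean values over the space of lattices, *Acta Math.* 94 (1955).
* [R2] C. A. Rogers, A note on coverings, *Mathematika* 4 (1957).
* [R3] C. A. Rogers, Lattice coverings of space, *Mathematika* 6 (1959).
* [Sch] W. Schmidt, Mittelwerte über Gitter, *Monatsh. Math.* 61 (1957).
* [Tr] J. Tropp, Freedman's inequality for matrix martingales, *Electron. Commun. Probab.* 16 (2011).
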